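\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1.}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Br}{Br}
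\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\title[$\pi_1$ of strata in genus at least six]{Fundamental groups of strata of abelian differentials of genus at least six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that in genus at least six, the inclusion of any component of any stratum of projectivized abelian differentials into the moduli space of pointed curves is injective on orbifold fundamental groups. Nothing is assumed about the zeroes, and the statement is false in genus five. By a theorem of Calderon and Salter, the fundamental group of each non-hyperelliptic component is therefore a framed mapping class group. The proof cuts translation surfaces along cylinders and strips until it reaches meromorphic strata of genus two and three, which can be studied through the Abel--Jacobi map.
\end{abstract}
\maketitle

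\section{Introduction}

Fix a partition $\kappa=\{k_1,\dots,k_p\}$ of $2g-2$, and let $\P\cH_\kappa$ be the stratum of abelian differentials, up to scale, with zeroes of orders $k_1,\dots,k_p$. Recording the divisor of a differential gives an inclusion
\[
\rho:\P\cH_\kappa\hookrightarrow\cM_{g,\kappa}
\]
into the moduli space of curves with a divisor of type $\kappa$. The orbifold fundamental group of the target is the mapping class group $\Mod_{g,\kappa}$. Salter \cite[Theorem A]{Sa} proved that $\rho_*$ is injective when $g\ge d(\kappa)+\max\{n(\kappa)+4,7\}$, where $n(\kappa)$ is the number of multiple zeroes and $d(\kappa)$ is the sum of their orders. This requires more than $g$ simple zeroes. We remove the condition on $\kappa$ and find the optimal condition on $g$.

\begin{maintheorem}\label{main}
Let $g\ge6$, let $\kappa$ be any partition of $2g-2$, and let $\P\cH$ be any component of $\P\cH_\kappa$. Then $\rho_*:\pi_1^{orb}(\P\cH)\to\Mod_{g,\kappa}$ is injective.
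\end{maintheorem}

Equivalently, every component of the preimage of $\P\cH_\kappa$ in the Teichm\"uller space $\cT_{g,p}$ is simply connected.

The horizontal vector field of a differential is a framing $\phi$ of the complement of its zeroes. Calderon and Salter \cite[Theorem A]{CS} showed that for $g\ge5$ and $\P\cH$ non-hyperelliptic, the image of $\rho_*$ is the \emph{framed mapping class group} $\Mod_{g,\kappa}[\phi]$, the stabilizer of the homotopy class of $\phi$.

\begin{maincor}
For every non-hyperelliptic component $\P\cH$ of a stratum of genus $g\ge6$,
\[
\pi_1^{orb}(\P\cH)\cong\Mod_{g,\kappa}[\phi].
\]
In particular, these framed mapping class groups are finitely presented.
\end{maincor}

\para{The conjecture of Kontsevich--Zorich}
Kontsevich and Zorich \cite{KZ} predicted that components of strata are aspherical, with fundamental groups commensurable to mapping class groups. Chen, Huang, Qiu and Yu \cite{CHQY} have shown that asphericity fails for the principal strata of genus at least $3$, and that commensurability with an ordinary mapping class group fails for those of genus at least $7$. The framed form of the prediction about $\pi_1$ survives, and Theorem \ref{main} establishes it for $g\ge6$.

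\para{The genus bound}
Some bound is needed. By work of Looijenga--Mondello \cite{LM}, Wajnryb \cite{Wj} and Giannini \cite{Gi}, $\rho_*$ has a kernel for $\cH_4^{odd}$ and $\cH_{3,1}$. In Section \ref{S:five} we check that it also has one for both non-hyperelliptic components of $\P\cH_8$, so that $6$ cannot be replaced by $5$. The obstruction there is the vanishing of tautological classes on the nonvarying strata, due to Chen \cite{C1}. Chen recently proved that no non-hyperelliptic component of genus at least $6$ is nonvarying \cite{C2}, so the two thresholds agree. We do not determine which strata of genus at most $5$ have injective monodromy.

\para{Overview of the argument}
A stratum with few zeroes does not dominate $\cM_g$, and has no points that can move on a fixed curve. We create such points by cutting. Cutting along a cylinder and a strip crossing it lowers the genus by one and creates a double pole. Each further parallel strip does the same. Since $g\ge6$, we reach genus three with at least three double poles, and genus two with at least four. In Section \ref{S:low} we show that these marked meromorphic strata are simply connected.

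To return to genus $g$, we trivialize the universal cover over the regions where given cuts can be made. The trivializations can be chosen to agree because the complexes indexing the cuts are simply connected. This is proved in Section \ref{S:complexes}, where simple poles are used to correct winding numbers. In Sections \ref{S:extend} and \ref{S:proof} we extend the trivialization to the whole stratum, using the flat geometry of Section \ref{S:strata}.

\para{Related work}
As in \cite{Sa}, the algebro-geometric input is a theorem of Shimada \cite{Sh}, although we need it only in genus two. Complexes of curves and arcs with prescribed winding numbers were studied by Randal-Williams \cite{RW} and Calderon--Salter \cite{CS}. We need connectivity in lower genus, and obtain it from the Morse theory of Bestvina--Brady \cite{BB}. Strip decompositions of meromorphic differentials appear in \cite{Bo,BS,HKK}, and Lemma \ref{chambers} is a version of the principle of Bridgeland--Smith that walls have ends. King--Qiu \cite{KQ} and Qiu \cite{Qi} used the resulting flip graphs to compute fundamental groups of spaces of quadratic differentials with simple zeroes.

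\subsection{Notational conventions and basic terminology}
A \emph{framed surface} $F$ is a connected oriented surface of finite type with a nowhere vanishing vector field $\phi$. Its genus is always denoted $h$. We pass freely between punctures and boundary circles. The \emph{order} of a puncture is minus the index of $\phi$ there. Punctures of order $\ge0$ are \emph{zeroes} and the others are \emph{poles}. Poles of order $-1$, $-2$ and $\le-2$ are \emph{simple}, \emph{double} and \emph{higher}, respectively.

We write $w$ for the winding number relative to $\phi$, and call a simple curve or arc \emph{admissible} if $w=0$. Sliding across a puncture of order $k$ changes $w$ by $\pm k$. Twisting about a boundary circle of order $k$ changes the winding number of an arc with one end there by $\pm(k+1)$. For a system $\sigma$ of disjoint curves or arcs, $F_\sigma$ is the cut surface, and $\sigma$ is \emph{nonseparating} if $F_\sigma$ is connected. A \emph{handle} is a one-holed torus in $F$.

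A subspace of $U$ is \emph{$\pi_1$-trivial} if all its loops are null-homotopic in $U$. We use the following form of the nerve lemma.

\begin{lemma}\label{carrier}
Let $Y$ be a simply connected $2$-complex. Assign to each cell $y$ a nonempty open subset or subcomplex $U_y\subset U$, with $U_y\subset U_{y'}$ when $y'$ is a face of $y$. Suppose $U_y$ is connected for vertices and edges, and $\pi_1$-trivial for vertices. Then every covering of $U$ has sections $s_v$ over the sets $U_v$, such that $s_v=s_{v'}$ on $U_e$ for each edge $e=vv'$. One value of one $s_v$ determines the family.
\end{lemma}
\begin{proof}
The sets of sections over the $U_v$ form a local system on $Y$.
\end{proof}

We call such a family of sections \emph{coherent}, and we call the $U_y$ \emph{carriers}.

\section{Complexes of admissible curves and arcs}\label{S:complexes}

\subsection{Statement of main results}
Let $\cC(F)$ be the complex of nonseparating systems of admissible closed curves.

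For arcs, fix nonempty finite sets of base points $\Delta_0,\Delta_1\subset\partial F$ at which $\phi$ points inward and outward, respectively. Arcs run from $\Delta_0$ to $\Delta_1$ and are tangent to $\phi$ at their ends. Let $\cA(F)$ be the complex of nonseparating systems of admissible arcs. The \emph{rank} of $F$ is $r=2h+r'-1$, where $r'$ is the number of boundary circles carrying base points. Cutting along a nonseparating arc duplicates its endpoints and lowers $r$ by one.

A simple pole with no base point is \emph{spare}, and $\ell$ denotes the number of spare poles. Cutting along a vertex of $\cC(F)$ lowers $h$ by one and raises $\ell$ by two.

Arcs are \emph{based at a double pole} if $\Delta_0=\{b_0\}$ and $\Delta_1=\{b_1\}$ are the two horizontal directions at such a pole. Disjoint arcs are then ordered from bottom to top at each end. Two arcs are \emph{parallel} if the two orders agree, and they \emph{cross} otherwise. Cutting along a nonseparating system of $j$ parallel admissible arcs lowers $h$ by $j$ and splits the pole into $j+1$ double poles. Cutting along two crossing admissible arcs lowers $h$ by one and leaves a pole of order $-4$. An arc is \emph{above} a system if it joins the top copies of $b_0$ and $b_1$ in the cut surface.

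A \emph{parallel pair} is an edge of $\cA(F)$ whose arcs are parallel. Define a $2$-complex $\cP(F)$ as follows. Its vertices are the parallel pairs. Two are joined by an edge if their union is a triangle of $\cA(F)$. A $2$-cell is attached along every closed edge path whose vertices lie in one simplex of $\cA(F)$ with at most four arcs.

\begin{proposition}\label{curves}
The complex $\cC(F)$ is
\begin{enumerate}
\item nonempty if $h\ge1$;
\item connected if $h\ge3$, or if $h=2$ and $\ell\ge2$;
\item simply connected if $h\ge5$, or if $h=4$ and $\ell\ge2$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{arcs}
The complex $\cA(F)$ is
\begin{enumerate}
\item nonempty if $r\ge1$ and $\ell\ge1$, or if $r\ge3$ and $h\ge1$;
\item connected if $r\ge2$ and $\ell\ge3$, or if $h\ge2$ and $\ell\ge2$, or if $h\ge3$;
\item simply connected if $\ell\ge4$ and either $h\ge3$, or $h=2$ and the arcs are based at a double pole.
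\end{enumerate}
\end{proposition}

\begin{proposition}\label{pairs}
If $h\ge5$, then $\cA(F)$ is simply connected. So is $\cP(F)$, when the arcs are based at a double pole.
\end{proposition}

\subsection{Some preliminary results}
We use the following facts about unframed surfaces.
\begin{itemize}
\item[(T1)] The complex of nonseparating curve systems is $(h-2)$-connected \cite{Ha}. For $h\ge3$, the graph of handles, with edges for disjointness, is connected \cite{HV}.
\item[(T2)] The complex of nonseparating arc systems is $(r-2)$-connected \cite{Ha}, \cite[\S4]{Wa}.
\item[(T3)] A \emph{tether} is an arc from a fixed boundary point to a puncture. The complex of disjoint tethers to distinct members of a set of $j$ punctures is $(j-2)$-connected \cite[Proposition 7.2]{HW}.
\item[(T4)] The complex of separating curves with positive genus on both sides is $(h-3)$-connected. For closed surfaces this is \cite[Theorem 1.1]{Lo}. The general case follows because filling in a puncture induces a map whose fibers are trees \cite{KLS}.
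\end{itemize}
The connectedness and simple connectivity in (T3) persist if the feet of the tethers may slide around the boundary circle. Indeed, a tether is joined to its twist about that circle by a path of length two which becomes a backtrack when the feet may slide. So every loop lifts to a loop, up to backtracks.

Now choose $j$ punctures of the same nonzero order and fill them in, obtaining a surface $\bar F$. A \emph{lift} of a system in $\bar F$ is an isotopy class in $F$ mapping to it. Any two lifts are related by \emph{slides} across the chosen punctures, and a slide is specified by a tether.

Let $\bar\alpha$ be a nonseparating arc in $\bar F$, or a nonseparating oriented curve with $\chi(\bar F)<0$. Form a cube complex $Q(\bar\alpha)$ with one $i$-cube for each isotopy class of representatives passing through exactly $i$ chosen punctures. The vertices of this cube are the $2^i$ lifts obtained by pushing the representative off those punctures. Its \emph{band} is a regular neighborhood of the representative. The function $w$ extends affinely over each cube and is nonconstant on edges.

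\begin{lemma}\label{level}
Every level set of $w$ on $Q(\bar\alpha)$ is connected if $j\ge2$, and simply connected if $j\ge3$.
\end{lemma}
\begin{proof}
The space of unparametrized representatives of $\bar\alpha$ is contractible \cite{Gr}. The complex $Q(\bar\alpha)$ is dual to its stratification by incidence with the chosen punctures, so it is simply connected by transversality. The ascending and descending links of a vertex are the complexes of tethers from its two sides. The claim follows from (T3) and the Morse lemma \cite[Corollary 2.6]{BB}.
\end{proof}

An \emph{exchange} replaces one of the two middle vertices of a square by the other. It preserves winding numbers, and it is induced by a half-twist supported in the band. An exchange of a system is an exchange of one member, in a band disjoint from the other members.

\begin{lemma}\label{exchange}
If $j\ge3$, two lifts of a nonseparating pair of arcs $(\bar\alpha,\bar\beta)$ with the same winding numbers are related by exchanges.
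\end{lemma}
\begin{proof}
Call lifts equivalent if they are related by exchanges. Positive slides of $\alpha$ along disjoint tethers to different punctures differ by an exchange. By (T3), all positive slides of $\alpha$ in a given lift therefore have equivalent results. If two lifts differ by an exchange, we can slide a third puncture along a tether disjoint from it. So positive sliding of $\alpha$ is a well-defined operation on equivalence classes, as are the other three kinds of sliding. Opposite slides are inverse, and slides of $\alpha$ commute with slides of $\beta$. Thus $\Z^2$ acts transitively on the classes, and only its identity element preserves both winding numbers.
\end{proof}

In the rest of this section the chosen punctures are the spare poles. We record two observations, valid for both $\cC$ and $\cA$.
\begin{itemize}
\item[(L)] If $\ell\ge1$, every nonseparating system in $\bar F$ has an admissible lift, extending any given admissible lift of a subsystem. To correct one member, push a spare pole along a loop which crosses that member once and misses the others.
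\item[(M)] Suppose $\ell\ge2$ and the unframed complex of $\bar F$ is connected. Suppose that for some vertex $\bar\beta$, the complement of the band of each exchange between admissible lifts of $\bar\beta$ has a nonempty admissible complex. Then the admissible complex of $F$ is connected. Indeed, (L) joins any vertex to a lift of $\bar\beta$, and Lemma \ref{level} joins these lifts to each other.
\end{itemize}

\subsection{Proof of main results}

\begin{proof}[Proof of Proposition \ref{curves}]
If $a$ and $b$ meet once, then $w(T_ab)=w(b)\pm w(a)$. By the Euclidean algorithm, every handle contains a vertex. This proves (1). Every vertex lies in a handle, so (T1) gives (2) for $h\ge3$. For $h=2$, use (M) and (1).

For (3), assign to a simplex of the complex in (T4) the join of the complexes $\cC$ of its complementary pieces. At least two pieces have positive genus, so these carriers are connected. We claim that the carrier $\cC(F_1)*\cC(F_2)$ of a vertex is $\pi_1$-trivial. This is clear if one factor is connected, so by (2) we may assume that $F_1$ and $F_2$ have genus two and $\ell\ge2$.

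The fundamental group of the join is generated by squares $e,f,e',f'$ with $e,e'\subset F_1$ and $f,f'\subset F_2$. Suppose first that $e$ and $e'$ lie in a two-holed torus $V\subset F_1$ with no punctures and with connected complement. Then $F\setminus V$ has genus two and contains the spare poles. By (2), $f$ and $f'$ are joined in $\cC(F\setminus V)$, so the square is null-homotopic. In general, fix a handle $H\subset F_1$. The pure mapping class group of $F_1$ is generated by twists that preserve $H$ and one twist about a curve which spans such a $V$ with $H$ \cite[\S4.4]{FM}. So any two handles of $F_1$ are joined by a sequence in which consecutive handles lie in a common $V$. This decomposes every square into squares of the first kind, proving the claim.

By (T4) and Lemma \ref{carrier}, a covering of $\cC(F)$ has a coherent family of sections on the carriers. A separating curve disjoint from a vertex $e$ is disjoint from a handle of $F_e$, and the handle graph of $F_e$ is connected. So the sections agree at $e$. Every edge lies in a carrier. Hence the covering has a section.
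\end{proof}

\begin{proof}[Proof of Proposition \ref{arcs}]
The first case of (1) follows from (T2) and (L). The second reduces to the first on cutting along a vertex of $\cC(F)$. The first two cases of (2) follow from (M) and the two cases of (1). If $h\ge3$, every vertex lies in some $\cA(F_e)$ with $e\in\cC(F)$. These subcomplexes are connected, and they meet for adjacent $e$. Since $\cC(F)$ is connected, so is $\cA(F)$.

For (3), let $F'$ be the complement of the band of an exchange between admissible arcs. We claim that $\cA(F')$ is connected. The surface $F'$ has at least two spare poles, so this follows from (2) if $h\ge3$. If $h=2$, apply (M) to an arc $\bar\beta$ above the band. Removing a second band along $\bar\beta$ leaves three circles with base points. Each band has one simple pole on either side of an admissible arc, so these circles have orders $-3,-4,-3$. Boundary twists change the winding number of an arc between the first two circles by $2$ and by $3$. So this arc can be made admissible, and the claim follows.

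Now fix a covering of $\cA(F)$. If $\alpha$ and $\alpha'$ differ by an exchange, identify the fibers over them along a path $\alpha,u,\alpha'$ with $u\in\cA(F')$. By the claim, this does not depend on $u$. Exchanges are the edges of the level set $w=0$ in $Q(\bar\alpha)$. A $2$-cell of this level set has a band containing three spare poles. The complement of that band contains an admissible arc by (1), so the identifications around the $2$-cell compose to the identity. By Lemma \ref{level}, the fibers over all admissible lifts of $\bar\alpha$ are canonically identified.

An admissible lift of an edge $\{\bar\alpha,\bar\beta\}$ identifies the fibers belonging to $\bar\alpha$ and $\bar\beta$. This identification is unchanged by an exchange of one arc, since the other arc can serve as $u$. By Lemma \ref{exchange}, it is independent of the lift. Triangles lift by (L). We obtain a local system on the unframed complex of $\bar F$, which is trivial by (T2). Hence the covering is trivial.
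\end{proof}

\begin{proof}[Proof of Proposition \ref{pairs}]
We begin with $\cP(F)$ in the presence of spare poles.

\step{Step 1: $\cP(F)$ is connected if $h\ge2$ and $\ell\ge3$}
For any edge of $\cA(F)$, Proposition \ref{arcs}(1) gives an arc from the top copy of $b_0$ to the bottom copy of $b_1$, and it crosses both arcs of the edge. So the crossing edges form a connected graph on the vertices of $\cA(F)$. The parallel pairs with a given lower arc are connected by Proposition \ref{arcs}(2), and every crossing edge has an arc above it. This proves the claim.

\step{Step 2: $\cP(F)$ is simply connected if $h\ge3$ and $\ell\ge4$}
Fix a covering. The pairs containing a given arc $\alpha$ span copies of the complexes $\cA^+$ and $\cA^-$ of arcs above and below $\alpha$. These are simply connected by Proposition \ref{arcs}(3). They are joined by mixed edges $(u,v)$. For fixed $u$ the possible $v$ form a connected complex, and each crossing edge of $\cA^+$ has a common $v$. So all mixed edges identify the sections over $\cA^+$ and $\cA^-$ in the same way. The covering is therefore trivial over the pairs containing $\alpha$. Let $L(\alpha)$ be its set of sections there.

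For an edge $\{\alpha,\beta\}$ of $\cA(F)$, choose $u$ above it, and identify $L(\alpha)$ with $L(\beta)$ along the edge from $\{\alpha,u\}$ to $\{\beta,u\}$. The choices of $u$ form a connected complex, so this is well defined. If $\alpha$ and $\beta$ are parallel, it agrees with evaluation at the vertex $\{\alpha,\beta\}$. A triangle of $\cA(F)$ either consists of parallel arcs, or has a complement of positive genus and hence an arc above it. In both cases the identifications around it compose to the identity. Since $\cA(F)$ is simply connected, the sets $L(\alpha)$ have a compatible family of elements. This family is a section of the covering.

\step{Step 3: removing the spare poles}
Let $\cK$ be $\cA$ or $\cP$. We show that $\cK(F)$ is simply connected, first when $h\ge4$ and $\ell\ge2$, and then when $h\ge5$. In both cases $\cC(F)$ is simply connected. Assign to its simplex $\sigma$ the carrier $\cK(F_\sigma)$. By what has already been proved, the carriers of vertices are simply connected and those of edges are connected.

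The carrier of a triangle $\{e_1,e_2,e_3\}$ is nonempty unless $\cK=\cP$ and $h=4$. In that case choose a nonseparating system of parallel arcs $\alpha_0,\dots,\alpha_3$, such that $e_i$ crosses $\alpha_i$ once and misses the others. Make them admissible by pushing a spare pole along dual loops disjoint from the $e_i$. The three pairs $\{\alpha_0,\alpha_i\}$ bound a $2$-cell. Its vertices lie in the three edge carriers and its edges lie in the three vertex carriers. So the local system in Lemma \ref{carrier} still extends over the triangle.

A covering of $\cK(F)$ thus has a coherent family of sections. They agree at each vertex $\tau$ of $\cK(F)$, because $\cC(F_\tau)$ is connected. Each edge lies in a carrier, because its complement has positive genus. Hence the covering has a section.
\end{proof}

\section{Marked strata}\label{S:strata}

Let $\P Z(F)\subset\cT(F)$ be the set of marked Riemann surfaces carrying a meromorphic differential whose horizontal field is homotopic to $\phi$. Let $Z(F)$ be the set of these differentials together with a \emph{grading}, that is, a continuous branch of the angle from $\phi$ to the horizontal field. This is a principal $\C$-bundle over $\P Z(F)$, and we identify the coverings of the two spaces. For a disconnected surface, $Z$ means the product over its components. Forgetting a zero of order $0$ is a bundle with contractible fibers.

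Let $k_i$ be the orders of the punctures $z_i$, and let $S_h$ be the closed surface. Then $\P Z(F)$ is a single fiber of the lift $\cT(F)\to H^1(S_h;\R)$ of the Abel--Jacobi map
\begin{equation}\label{AJ}
(C,z)\longmapsto\cO\Bigl(\sum k_iz_i\Bigr)\otimes K_C^{-1}\in H^1(S_h;\R/\Z).
\end{equation}
Indeed, this lift records the winding numbers of the multivalued differential with unitary monodromy and the given divisor; compare \cite{Ve}. In particular, $Z(F)$ is contractible in genus zero.

\subsection{Strips}
Take $\phi$ to be the standard horizontal field near each higher pole. There is then a unique way to extend the marking to the circle of directions at that pole so that the grading vanishes on it. This is because rotating the circle changes the grading at a nonzero rate. A maximal horizontal strip from pole to pole therefore determines an admissible arc. For a system $\sigma$, let $Z_\sigma\subset Z(F)$ be the open set where every arc of $\sigma$ is a strip.

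Suppose instead that $F$ has no poles, and let $c\in\cC(F)$. Let $Z_c$ be the open set where $c$ is the core of a cylinder. Use the $\C$-action to make $c$ vertical, of length one, with a fixed grading. The strips are now the maximal horizontal rectangles running from one side of the cylinder to the other. For a nonempty system $\sigma$ of arcs in $F_c$, let $Z_{c,\sigma}$ be the set where they are strips.

\begin{lemma}\label{cut}
The spaces $Z_\sigma$ and $Z_{c,\sigma}$ are bundles with contractible fibers over $Z(F_\sigma)$ and $Z(F_{c\cup\sigma})$.
\end{lemma}
\begin{proof}
Remove the strips, and glue a half-plane to each of their boundary lines. In the second case, first replace the cylinder by two half-infinite cylinders. Conversely, remove the corresponding maximal half-planes and insert strips. The gradings match because they vanish along the cuts. The fiber consists of the widths and shears of the strips, and the height and twist of the cylinder.
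\end{proof}

\begin{lemma}\label{nonempty}
The space $Z(F)$ is nonempty if $h=1$ and $F$ has at least two poles, or if $h\ge2$ and $F$ has a higher pole.
\end{lemma}
\begin{proof}
Over a fixed marked torus, the lift of \eqref{AJ} gives an affine equation $\sum k_iz_i=\text{const}$ with at least three nonzero coefficients. This hyperplane is not one of those on which some $z_i-z_j$ is a period, so it contains a configuration of distinct points. If $h\ge2$, Proposition \ref{arcs}(1) gives an admissible arc from a higher pole to itself. Cut along it and use induction.
\end{proof}

\subsection{Boundary faces}
The real oriented blow-up of the multi-scale compactification \cite{BCGGM} lifts to a manifold with corners whose interior is $\P Z(F)$. Coverings and their sections extend to it uniquely. Call a connected subsurface $R\subset F$ a \emph{top} if it contains a pole and each of its boundary curves is a zero of $R$.

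\begin{lemma}\label{faces}
For a top $R$, the differentials with two levels and upper level $R$ form the interior of a boundary face $\partial_R$. This interior is a bundle with contractible fibers over the product of the spaces $\P Z$ of $R$ and of the components of $F\setminus R$. If $A\subset R$ is a smaller top, then $\partial_A\cap\partial_R$ is the part of $\partial_R$ lying over the face $\partial_A$ for $R$.
\end{lemma}
\begin{proof}
The upper level is connected and contains a pole, so the global residue condition of \cite{BCGGM} is vacuous. A point of the face therefore consists of arbitrary differentials on the pieces, up to positive scaling of each level, together with a welding and a marking. The curves of $\partial R$ have nonzero winding numbers. So given gradings on the pieces, there is exactly one welding and marking for which they fit together. The last assertion is the usual description of corners by level graphs.
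\end{proof}

Let $\alpha\in\cA(F)$ be based at a double pole, and let $A$ be a neighborhood of $\alpha$ and that pole. Widening the strip gives a homotopy equivalence $Z_\alpha\to\partial_A$. Also, strips of the upper level persist near a face. So if $\alpha\subset R$, a section over $Z_\alpha\subset Z(F)$ induces one over the part of $\partial_R$ lying over $Z_\alpha\subset Z(R)$.

\subsection{Chambers}
Suppose $F$ has $n$ zeroes and $m\ge1$ poles, all higher, and put $d=2h+n+m-2$. A differential with no horizontal saddle connection is a union of half-planes and $d$ strips \cite{Bo,BS}. Each strip is crossed by one saddle connection, and the periods of these identify the corresponding set $Z_\sigma$ with a product of $d$ upper half-planes. We call this set a \emph{chamber}. Two chambers are related by a \emph{flip} if they share a \emph{wall}, along which there are $d-1$ strips and one horizontal saddle connection. Apart from the one that becomes horizontal, a flip affects at most two of the saddle connections.

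A set of saddle connections of a chamber is nonseparating exactly when the remaining strips connect all the poles. Such sets are the independent sets of a matroid of rank $2h+n-1$. Shrinking such a set, if it is not the whole set, leads to the face whose top is its complement. For a single saddle connection, the lower level is a thrice-punctured sphere.

\begin{lemma}\label{chambers}
Consider a covering of a component of $Z(F)$. Sections over the chambers which agree across all walls extend to a section over the component.
\end{lemma}
\begin{proof}
We use induction on $d$, the case $d\le1$ being clear. By Lemma \ref{cut} and induction, applied to one factor at a time, the sections extend over each $Z_\alpha$. These extensions agree because chambers are dense. It remains to extend across the closed set $N$ of differentials with no strip.

At a point of $N$, each maximal half-plane is bounded by two rays and a chain of horizontal saddle connections. These chains persist nearby. A nearby differential has no strip exactly when the chain of each upper half-plane begins and ends at its greatest height, and the chain of each lower half-plane begins and ends at its least height. These are linear conditions on the imaginary parts of the periods. So $N$ is locally a convex cone with empty interior. Where this cone is not a hyperplane, its complement is locally connected and the section extends. Where it is a hyperplane, agreement of the two sides is a locally constant condition. It therefore suffices to find a point of the first kind in each component of $N$.

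Perturb the real parts of the periods so that there is no vertical saddle connection. The differential now lies in a chamber for the vertical foliation, so we can scale the imaginary parts to zero, staying in $N$. In the limit, the saddle connections in the chains generate relative homology. The cone in the $d$ imaginary directions then contains no line. Since $d\ge2$, it is not a hyperplane.
\end{proof}

The same proof shows that the chambers of any connected covering are connected by flips.

A component of $Z(F)$ is \emph{hyperelliptic} if its general member is anti-invariant under a hyperelliptic involution. Let $Z^\circ(F)$ be the union of the other components. A hyperelliptic component has at most two poles, and if it has two, the involution exchanges them \cite{Bo}.

\begin{lemma}\label{hyp}
Suppose $F$ has no zero of order $0$.
\begin{enumerate}
\item In a hyperelliptic component with two higher poles, no strip joins a pole to itself.
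\item If the only pole of $F$ is double, a chamber is hyperelliptic exactly when its strips cross pairwise.
\item If the cut surface in Lemma \ref{cut} is connected and has one or two poles, all double, then hyperelliptic components correspond under the bundle map.
\end{enumerate}
\end{lemma}
\begin{proof}
On a hyperelliptic component, the involution negates all period coordinates. It therefore preserves each strip and cylinder and rotates it by $\pi$. This gives (1) and the forward implications in (2) and (3). Conversely, if the strips cross pairwise, their rotations fit together with the exchange of the two half-planes. The resulting involution acts by $-1$ on homology, so it is hyperelliptic. In (3), an involution of the cut surface extends over the strips and the cylinder by rotation.
\end{proof}

\section{Linear systems in low genus}\label{S:low}

In this section $F$ has $m\ge1$ poles and $n$ zeroes, and $\bar F$ is obtained by filling in the poles.

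\subsection{Statement of main results}

\begin{proposition}\label{two}
\begin{enumerate}
\item If $h=2$ and $m\ge3$, then $Z(F)$ is connected, and so is the general fiber of $\P Z(F)\to\cT(\bar F)$.
\item If $h=1$, $m\ge3$, and all poles are double, then $Z(F)$ is connected.
\item If $h=2$, $m\ge4$, and all poles are double, then $Z(F)$ is simply connected.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{connected}
If $h\ge2$, $h+m\ge5$, and $F$ has a double pole, then $Z^\circ(F)$ is connected.
\end{proposition}

\begin{proposition}\label{three}
If $h=3$, $m\ge3$, and all poles are double, then $Z(F)$ is simply connected.
\end{proposition}

Suppose all poles are double. Over $(C,z)\in\cT(\bar F)$, the framing selects a square root $L$ of $\cO(\sum k_iz_i)\otimes K_C^{-1}$, where the sum runs over the zeroes. It has degree $m$, and the poles form a divisor in $|L|$. Let $|L|^\circ$ be the set of reduced divisors in $|L|$ that miss the zeroes. Let
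\[
\Lambda=\ker\bigl(\Br_m(\bar F)\to H_1(S_h;\Z)\bigr)
\]
be the simple braid group. By \eqref{AJ}, $\Lambda$ acts freely on $\P Z(F)$, and the fibers of $\P Z(F)/\Lambda\to\cT(\bar F)$ are the spaces $|L|^\circ$.

\subsection{Genus one and two}
We use two theorems on a dominant morphism $f:X\to J$ from a smooth connected variety to an abelian variety, with connected general fiber $X_y$.
\begin{itemize}
\item[(N)] If the fibers outside a set of codimension two have smooth points, then $\pi_1(X_y)$ surjects onto $\ker f_*$ \cite[Lemma 1.5]{No}.
\item[(S)] Suppose $X$ is the complement of a reduced hypersurface in a projective space bundle over $J$, and that outside a set of codimension two in $J$ this hypersurface cuts a reduced hypersurface on each fiber. Then $\pi_1(X_y)\cong\ker f_*$ \cite[Corollary 1.1 and Proposition 3.36]{Sh}.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{two}]
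(1) Let the poles have orders $-b_i$, and fix a general $(C,z)$. Lift the map $(P_i)\mapsto\sum b_iP_i$ from $C^m$ to the isogenous cover $J$ of the Picard variety for which it is surjective on $\pi_1$. Its critical locus has dimension one, hence codimension at least two. By purity its Stein factorization is \'etale, so its fibers are connected. Let $X\subset C^m$ be the configuration space of $C\setminus z$. The map is a submersion on $X$. Every component of $C^m\setminus X$ dominates $J$, so the image of $X$ omits only finitely many points. By (N), the lift of the map to universal covers has connected general fiber.

Our fiber lies over a value determined by $(C,z)$, and we must check that it behaves like a general one. Stratify $C^m$ by the collisions of poles with each other and with zeroes. As $(C,z)$ varies, the solutions of \eqref{AJ} in one stratum form a stratum of differentials. If these differentials have a pole, the equations are transverse \cite{Po,FP}, and by Sard's theorem they remain so for general fixed $(C,z)$. If they have no pole, they occur only for special $(C,z)$. Our value is thus a regular value on every stratum. By Thom's isotopy lemma, its fiber is isotopic to the nearby ones. Finally, $\P Z(F)\to\cT(\bar F)$ is a submersion, so its general fibers are dense and $\P Z(F)$ is connected.

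(2) Every $L$ is very ample and nonspecial. A general line in $|L|$ is transverse to the hypersurface of divisors that are nonreduced or meet $z$. It therefore deforms, without change of topology, to a general line in a general nearby linear system. By (N) and Zariski's theorem on general lines, $\pi_1(|L|^\circ)$ surjects onto $\Lambda$. So $\P Z(F)\to\cT(\bar F)$ is a submersion with nonempty connected fibers.

(3) Apply (S) to $\Sym^mC\to\Pic^mC$. For $m\ge5$ every $L$ is very ample. For $m=4$, exclude the finitely many bundles $K_C^2$ and $K_C(z_i+z_j)$. Any other $L$ maps $C$ birationally onto a plane quartic with one node or cusp, and it maps the $z_i$ to distinct points other than a cusp. In both cases a general pencil has simple branching, with distinct branch values that differ from the distinct values at the $z_i$. This gives the reducedness required in (S).

By the isotopy argument in (1), the general fiber of $\P Z(F)\to\cT(\bar F)$ is simply connected. So $\pi_1(\P Z(F))$ is normally generated by lifts of meridians about the hypersurface of special fibers. Every $L$ is base point free, so the map is a surjective submersion. Local sections show that these lifts are trivial.
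\end{proof}

\begin{proof}[Proof of Proposition \ref{connected}]
Forget the zeroes of order $0$. We use induction on $h$, starting from Proposition \ref{two}(1). Let $h\ge3$, and base arcs at a double pole. For $\alpha\in\cA(F)$, let $Z_\alpha^\circ$ be the part of $Z_\alpha$ over $Z^\circ(F_\alpha)$. It is connected by induction, and lies in $Z^\circ(F)$ by Lemma \ref{hyp}.

For an edge $\{\alpha,\beta\}$, the sets $Z_\alpha^\circ$ and $Z_\beta^\circ$ meet. If $m\ge2$ this follows from Lemma \ref{nonempty}, since then $Z_\alpha^\circ=Z_\alpha$. If $m=1$, add an arc above the edge and use Lemmas \ref{nonempty} and \ref{hyp}(1). Since $\cA(F)$ is connected, all the $Z_\alpha^\circ$ lie in one component. It does not depend on the double pole, because arcs at two different poles can be chosen disjoint and jointly nonseparating. So this component is preserved by the stabilizer of $\phi$ in the mapping class group.

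By Boissy's classification \cite[Theorem 1.2]{Bo}, non-hyperelliptic components of a meromorphic stratum of genus at least two are distinguished by spin parity, which is determined by $\phi$. So the stabilizer of $\phi$ permutes the components of $Z^\circ(F)$ transitively, and there is only one.
\end{proof}

\subsection{Genus three}

\begin{proof}[Proof of Proposition \ref{three}]
Forget the zeroes of order $0$, and use induction on $n$. The space $\P Z(F)$ is connected. Let $\widetilde Z$ be its universal cover, and let $G=\pi_1(\P Z(F)/\Lambda)$ be the group of all lifts to $\widetilde Z$ of elements of $\Lambda$. We must show that $G\to\Lambda$ is injective. We will construct splittings, show that they coincide, and deduce that they are surjective.

For a subsurface $R$ containing all the poles, put
\[
\Lambda_R=\Lambda\cap\Br_m(\bar R),\qquad T(R)=\ker\bigl(\Br_m(\bar R)\to H_1(\bar R;\Z)\bigr).
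\]
The group $T(R)$ is generated by half-twists, since $\pi_1(\Sym^m\bar R)=H_1(\bar R;\Z)$. The group $\Lambda$ is generated by $T(F)$ and one push of a pole around each of any $n-1$ zeroes. For a nonseparating pair of arcs $\gamma,\gamma'$ with ends at zeroes of $R$,
\begin{equation}\label{gen}
T(R)=\langle T(R_\gamma),T(R_{\gamma'})\rangle.
\end{equation}
Indeed, the two subgroups are the stabilizers of $\gamma$ and $\gamma'$, and every exchange of the pair is induced by an element of one of them. By Lemma \ref{exchange}, the group they generate is transitive on the $T(R)$-orbit of the pair. It also contains the stabilizer of the pair.

\step{Step 1: splittings}
Base arcs at one pole. An arc $\alpha\in\cA(F)$ closes up to a curve $\bar c\subset\bar F$ whose lifts have odd winding numbers. The level set $w=0$ in $Q(\bar c)$ is simply connected by Lemma \ref{level}. Its cells of dimension $j-1$ lie in $j$-cubes. The band $A$ of such a cube is an annulus containing $j$ poles, whose two sides have winding numbers of opposite signs. So $A$ is a top, and $Z(A)$ is contractible. The complement $F\setminus A$ has genus two and $m-j+2$ poles.

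By Proposition \ref{two} and Lemmas \ref{nonempty} and \ref{faces}, the face $\partial_A$ is simply connected for $j=1$, connected for $j=2$, and nonempty for $j=3$. The face of an edge meets the face of each endpoint in a corner, whose inclusion in the former is a homotopy equivalence. So an edge matches the lifts to $\widetilde Z$ of the faces of its endpoints. Around a $2$-cell with band $A$, these matchings can be computed with the differential on $F\setminus A$ held fixed. They compose to the identity because $Z(A)$ is contractible.

Hence a lift $\tilde\alpha$ of $Z_\alpha$ determines a unique matching family of lifts of all these faces. Each element of $\Lambda$ has a unique lift preserving this family. This defines a splitting $s_{\tilde\alpha}:\Lambda\to G$. Its image contains every element of $G$ that carries $\tilde\alpha$ to a member of the family. Note that all vertices lying in the band of an edge are matched through the face of that edge, since they form a connected tether graph.

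\step{Step 2: restriction to a face}
Let $\gamma$ be a nonseparating saddle connection of a chamber, let $R=F_\gamma$, and let $\Phi$ be a lift of $\partial_R$. Let $T_\Phi\le G$ be generated by the meridians about collisions of two poles in $\Phi$. The space $Z(R)$ is connected, so $\Phi$ is adjacent to some $\tilde\alpha$ with $\alpha\in\cA(R)$. We claim that
\begin{equation}\label{restrict}
s_{\tilde\alpha}(\Lambda_R)\text{ depends only on }\Phi\text{, and contains }T_\Phi.
\end{equation}

If $\gamma$ joins distinct zeroes, or if $m\ge4$, then $Z(R)$ is simply connected, by induction or by Proposition \ref{two}(3). The level set of $\bar c$ in $R$ is connected, and its vertices and edges give connected corners and nonempty corners of $\Phi$, respectively. So the lifts adjacent to $\Phi$ form a matching family. Then $s_{\tilde\alpha}(\Lambda_R)$ consists of the lifts that preserve $\Phi$, which proves \eqref{restrict}.

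Otherwise $R$ has genus two, $m=3$, and the fibers over $\cT(\bar R)$ are punctured pencils $|L|^\circ$. Consider the lifts of elements of $\Lambda_R$ that preserve a component in $\Phi$ of the preimage of a general fiber. This group does not depend on the component, because the general fibers form a connected locally trivial family. It surjects onto $\Lambda_R$ by Proposition \ref{two}(1). It contains $T_\Phi$, because no pencil consists entirely of nonreduced divisors. So it suffices to show that it lies in the image of $s_{\tilde\alpha}$.

Take the general fiber near a general point of the corner with $\tilde\alpha$. The curve then degenerates to a genus one curve $E$ joined at two points $x,y$ to a projective line, and $L$ degenerates to a nonspecial bundle of degrees $2$ and $1$ on these components. The limit pencil is a pencil of degree two on $E$. The condition on it is $L_E^2\cong\cO(\sum k_iz_i-2x-2y)$, so for general $x,y,z$ its members through $x$ and $y$ are distinct, reduced, and disjoint from $z$. Outside small discs about these two members, one pole lies in the neck and two lie on $E$. This part of the fiber is close to faces with $j=1$. Inside the discs, exactly two poles lie in the neck, and the fiber is close to closed faces with $j=2$. A path in the lifted fiber thus passes only through matching lifts. This proves \eqref{restrict}.

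\step{Step 3: the splittings agree on $T(F)$}
Fix a chamber of $\widetilde Z$. A nonseparating saddle connection or pair determines a lifted face, and we write $T_\gamma$ or $T_{\gamma\gamma'}$ for its group of collision meridians. The top of such a face has connected $Z$, and any arc between two of its poles can be collapsed by Lemma \ref{nonempty}. So $T_\gamma$ and $T_{\gamma\gamma'}$ surject onto $T(F_\gamma)$ and $T(F_{\gamma\cup\gamma'})$. The first map is injective by \eqref{restrict}. Also $T_{\gamma\gamma'}\le T_\gamma\cap T_{\gamma'}$, because collisions persist near a corner. For a nonseparating triple, \eqref{gen} now gives
\[
T_\gamma=\langle T_{\gamma\gamma'},T_{\gamma\gamma''}\rangle\le\langle T_{\gamma'},T_{\gamma''}\rangle.
\]

The matroid of saddle connections has rank at least six. Extending a pair to a basis, we see that the group $N$ generated by all the $T_\gamma$ is generated by those of any one nonseparating pair. A flip leaves some such pair unaffected. So $N$ is the same for all chambers of $\widetilde Z$.

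Given $\tilde\alpha$, choose a chamber in it and a pair that is nonseparating in $F_\alpha$. By \eqref{restrict} and \eqref{gen}, $N=s_{\tilde\alpha}(T(F))$.

\step{Step 4: the splittings agree}
If $n=1$ then $\Lambda=T(F)$, so suppose $n\ge2$. Let $\tilde\alpha$ and $\tilde\beta$ meet, where $\{\alpha,\beta\}$ is an edge of $\cA(F)$. The set $Z_{\alpha\cup\beta}$ is connected by Proposition \ref{two}. By Lemma \ref{nonempty}, it contains a meridian about a collision of any given zero with a pole other than the base pole. This meridian preserves both $\tilde\alpha$ and $\tilde\beta$. With Step 3, this shows that $s_{\tilde\alpha}=s_{\tilde\beta}$.

It follows that all $\tilde\alpha$ adjacent to a face $\Phi$ as in Step 2 give the same splitting. If $\gamma$ joins distinct zeroes, this holds because $Z(R)$ is simply connected and $\cA(R)$ is connected. If $\gamma$ is a loop, it holds by \eqref{restrict}, because $\Lambda_R$ and $T(F)$ generate $\Lambda$.

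So each nonseparating saddle connection of a chamber of $\widetilde Z$ determines a splitting. Consider a nonseparating pair, one of whose members joins distinct zeroes. Its complement has genus at least two, so its face is adjacent to some $\tilde\alpha$, and both members determine $s_{\tilde\alpha}$. Such pairs connect all the nonseparating saddle connections of a chamber. Thus each chamber determines one splitting, and a flip does not change it.

\step{Step 5: surjectivity}
The common splitting $s$ has normal image, since the deck group of $\widetilde Z$ permutes the lifts $\tilde\alpha$. Let $W$ be the space of triples $(C,z,D)$ with $(C,z)\in\cT(\bar F)$ and $D\in|L|$. Each of its components has dimension at least $n+m+3$. The complement of $\P Z(F)/\Lambda$ in $W$ is a union of strata of differentials of smaller dimension. So $W$ is irreducible, and the locus in $\cT(\bar F)$ where $L$ is special has codimension at least two.

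Away from this locus, $W$ is a projective space bundle and is simply connected. Hence $G$ is normally generated by meridians about the collision divisors in this part of $W$. Hyperelliptic components do not occur among these. They require $m=3$, and two points of $D$ then move in the hyperelliptic pencil, so $L$ is special. The group $\Lambda$ is transitive on arcs joining two poles, and on arcs joining a pole to a given zero. So by Proposition \ref{connected}, there remain one irreducible divisor for two poles and one for each zero. Each has a meridian in $Z_\alpha$, and such a meridian lies in $s(\Lambda)$. Therefore $G=s(\Lambda)$.
\end{proof}

\section{Extending sections}\label{S:extend}

The regions $Z_\alpha$ do not cover a stratum. Here we show that sections over them nevertheless extend. Throughout, all poles of $F$ are double and arcs are based at one of them.

\subsection{At least three poles}

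\begin{proposition}\label{extend3}
Let $h\ge3$ and $m\ge3$. Suppose a covering of $Z(F)$ has sections $s_\alpha$ over $Z_\alpha$ for all $\alpha\in\cA(F)$, which agree on $Z_{\alpha\cup\beta}$ for every edge. Then they extend to a section over $Z(F)$.
\end{proposition}
\begin{proof}
We use lexicographic induction on $(h,n)$. For $h=3$, the space $Z(F)$ is simply connected and $\cA(F)$ is connected, so the claim holds.

Let $h\ge4$, and let $\gamma$ be a nonseparating saddle connection of a chamber. Its face is homotopy equivalent to $Z(F_\gamma)$, and the $s_\alpha$ induce a family of the same kind there. By induction this family extends to a section $s_\gamma$ over the face, and hence over the chamber.

Let $\gamma,\gamma'$ be a nonseparating pair. The top $R=F_{\gamma\cup\gamma'}$ has genus at least two, so $Z(R)$ is connected and contains a nonempty $Z_\alpha$. In the closure of the chamber, choose a path in $\partial_R$ with constant upper level which joins the faces of $\gamma$ and $\gamma'$. Move the upper level into $Z_\alpha$. There both $s_\gamma$ and $s_{\gamma'}$ agree with $s_\alpha$, so they agree on the chamber.

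Any two nonseparating saddle connections form nonseparating pairs with a third, so each chamber receives one section. A flip leaves some $\gamma$ unaffected, so these sections agree across walls. Apply Lemma \ref{chambers}. The resulting section agrees with $s_\alpha$ on the chambers of $Z_\alpha$, as we see by taking $\gamma$ nonseparating in $F_\alpha$.
\end{proof}

\subsection{One pole}
With only one pole, hyperelliptic faces appear and have to be avoided.

\begin{proposition}\label{extend1}
Let $h\ge5$ and $m=1$, and suppose $F$ has no zero of order $0$. Suppose a covering of $Z^\circ(F)$ has sections $s_\tau$ over $Z_\tau$ for all parallel pairs $\tau$, which agree on $Z_{\tau\cup\tau'}$ for every edge of $\cP(F)$. Then they extend to a section over $Z^\circ(F)$.
\end{proposition}
\begin{proof}
We use induction on $n$. Strips have classes in $H_1(S_h;\Z/2)$, and those of a chamber span. A set of strips is nonseparating exactly when it is linearly independent, and two strips cross exactly when their intersection number is odd. The saddle connection of a strip joins distinct zeroes exactly when the other strips span. Two parallel strips cannot be adjacent at both ends, since they would enclose a zero of order $0$.

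\step{Step 1: the strips of a chamber or wall contain a parallel pair, unless they cross pairwise}
Suppose two of them are parallel and dependent. If one is null-homologous, it cuts $F$ into two parts of positive genus. An adjacent chamber has at least two nonseparating strips in each part, and a wall omits only one strip. So we can take one strip from each part. Otherwise the two strips have the same nonzero class and enclose a part of positive genus. A nonseparating strip in that part forms a parallel pair with either of them.

By Lemma \ref{hyp}, every chamber of $Z^\circ(F)$ therefore contains a parallel pair.

\step{Step 2: if $\tau\cup\tau'$ is independent, then $s_\tau=s_{\tau'}$ on $Z_{\tau\cup\tau'}$}
If the pairs share an arc, or if an arc of one is parallel to an arc of the other, they are joined by edges of $\cP(F)$ within their union. Otherwise $F_{\tau\cup\tau'}$ has genus $h-3\ge2$ and poles of orders $-2,-2,-4$. So $Z_{\tau\cup\tau'}$ is connected, and it contains a point with a further strip $u$ above the four. At that point, use the path $\tau,\{a,u\},\{a',u\},\tau'$ with $a\in\tau$ and $a'\in\tau'$.

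\step{Step 3: all $s_\tau$ agree on a chamber}
For $n=1$ this is Step 2. In general, inserting an intermediate pair if $\tau$ and $\tau'$ span the same plane, we may assume that $\tau\cup\tau'$ satisfies at most one linear relation. It then lies in a spanning set of at most $2h+1$ strips. The chamber has $2h+n-1$ strips. So if $n\ge3$, we can shrink a saddle connection that joins distinct zeroes and misses $\tau\cup\tau'$, and apply induction on the resulting face.

Let $n=2$. We may write the strips as $\sigma\cup\{x,y\}$, where $\sigma\cup x\supset\tau$ and $\sigma\cup y\supset\tau'$ are bases. By Step 2 each basis determines one section, and the two agree if $\sigma$ contains a parallel pair. So suppose the $2h-1$ arcs of $\sigma$ cross pairwise. Let $I,I'\subset\sigma$ be the nonempty sets of arcs parallel to $x$ and to $y$. The sum of the arcs of $\sigma$ is orthogonal to $\sigma$, so it is not orthogonal to $x$ or to $y$. Hence $|I|$ and $|I'|$ are even. If $x$ and $y$ have different classes, we can therefore choose $a\in I$ and $b\in I'$ with $x+y\notin\{a,b,a+b\}$. Step 2 applies to $\{x,a\}$ and $\{y,b\}$.

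Suppose finally that $x$ and $y$ have the same class, so that $I=I'$. The set $I$ and the position of $x$ among the arcs of $\sigma$ at one end determine its position at the other. So if $x$ and $y$ were adjacent at one end, they would be adjacent at both, which is impossible. Flip $x$. The new strip has class $x'=x+u+v$, where $u$ lies just above $x$ at $b_0$, $v$ lies just below $x$ at $b_1$, and a half-plane counts as $0$. Here $u,v\in\sigma\cup\{0\}$, and $u\ne v$ because $I\ne\emptyset$. The flip does not affect the saddle connection of $y$. By the case $n=1$ on its face, the sections of $\sigma\cup x$ and $\sigma\cup x'$ agree across the wall. Since $x'\ne y$ in homology, the latter agrees with the section of $\sigma\cup y$, which is defined on both sides of the wall.

\step{Step 4: the sections agree across walls}
This is clear if the wall contains a parallel pair. Otherwise its strips cross pairwise, and we call it \emph{bad}. In a chamber of $Z^\circ(F)$, at most one strip can be omitted to give a bad wall. If there were two, they would both cross all the other strips. They would then either cross each other, making the chamber hyperelliptic, or be parallel and adjacent at both ends.

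On a bad wall, the horizontal saddle connection $\gamma$ lies on the bottom of one strip or half-plane and on the top of another. These are not the same strip, and they are not the two half-planes, since otherwise the rotations in Lemma \ref{hyp} would show that the component is hyperelliptic. By symmetry, assume that $\gamma$ lies on the bottom of a strip. Shrink this strip so that the zero on its top lands in the interior of $\gamma$ and divides it into $\gamma_1$ and $\gamma_2$.

Near the resulting point there are five walls, arranged cyclically. On one $\gamma$ is horizontal, on two $\gamma_1$ is, and on two $\gamma_2$ is. The two neighbors of the $\gamma$-wall are a $\gamma_1$-wall and a $\gamma_2$-wall, and neither is bad, by the first paragraph of this step. The strip systems of the two $\gamma_i$-walls differ by a flip of the surface in which $\gamma_i$ is collapsed, and flips preserve the property of crossing pairwise. So none of these four walls is bad. Going around through them shows that the sections agree across the $\gamma$-wall.

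Lemma \ref{chambers} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S:proof}

We now undo the cuts in three stages.

\begin{proposition}\label{onepole}
If $h\ge5$ and the only pole of $F$ is double, then $Z^\circ(F)$ is simply connected.
\end{proposition}
\begin{proof}
First let $F$ have genus $h\ge5$ and any number $m\ge1$ of poles, all double. Assign to a cell of $\cP(F)$ the carrier $Z_\sigma$, where $\sigma$ is the union of its arcs. The carriers are nonempty by Lemma \ref{nonempty}. For vertices and edges they are connected by Proposition \ref{connected}, since the cut surface has at least three poles or poles of different orders.

We claim that the carrier of a vertex $\tau=\{\alpha,\beta\}$ is $\pi_1$-trivial in $Z(F)$. For $h=5$ this is Proposition \ref{three}. For $h\ge6$, apply the claim inductively to $F_\alpha$, with arcs based at the pole of $\beta$. By Proposition \ref{pairs} and Lemma \ref{carrier}, any covering of $Z(F_\alpha)$ has a coherent family of sections indexed by parallel pairs. By Proposition \ref{extend3} for $F_\tau$, those belonging to pairs with lower arc $\beta$ extend over $Z_\beta\subset Z(F_\alpha)$. This proves the claim.

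Now let $m=1$, and forget the zeroes of order $0$. By the claim and Lemma \ref{carrier}, the universal cover of $Z^\circ(F)$ has a coherent family of sections. By Proposition \ref{extend1}, it has a section.
\end{proof}

From now on $S$ is a framed surface of genus $g\ge6$ with no poles and with zeroes of orders $\kappa$. Write $Z^\circ=Z^\circ(S)$ and $Z_c^\circ=Z_c\cap Z^\circ$.

\begin{proposition}\label{cylinder}
For every $c\in\cC(S)$, the space $Z_c^\circ$ is connected and simply connected.
\end{proposition}
\begin{proof}
Put one base point on each side of $c$. The complex $\cA(S_c)$ is simply connected by Proposition \ref{pairs}. Assign to a simplex $\sigma$ the carrier $Z_{c,\sigma}\cap Z^\circ$. By Lemmas \ref{cut} and \ref{hyp}, together with Propositions \ref{onepole} and \ref{connected}, the carriers of vertices are simply connected and those of edges are connected.

The carrier is nonempty whenever $|\sigma|\le4$. Indeed, after cutting along one arc of $\sigma$, the others are based at a double pole and their complement has genus at least two. Add an arc above them and apply Lemmas \ref{nonempty} and \ref{hyp}.

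So any covering of $Z_c^\circ$ has a coherent family of sections $s_a$. An arc and its twist about a side of $c$ have the same carrier and a common neighbor, so they have the same section. Every point of $Z_c^\circ$ has a strip. At a point with minimal horizontal flow, any two strips form nonseparating pairs with a third. These points are dense, so the $s_a$ agree on all overlaps and define a section.
\end{proof}

Fix a covering $\widetilde Z\to Z^\circ$, and let $L(c)$ be its set of sections over $Z_c^\circ$. Suppose $c$ and $c'$ cross once. After applying an element of $\widetilde{\mathrm{GL}}{}_2^+(\R)$, a point of $Z_c^\circ\cap Z_{c'}^\circ$ is a point where $c'$ gives a strip and the twist along $c$ lies in the interval for which that strip closes up. So this intersection is connected by Proposition \ref{connected}, and it identifies $L(c)$ with $L(c')$.

A \emph{transversal} on $X=(C,\omega)$ is a smooth simple closed curve along which $\operatorname{Re}\omega>0$. It is admissible, and it is nonseparating because its period is nonzero.

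\begin{lemma}\label{transversal}
A transversal $c$ on $X\in Z^\circ$ determines a bijection $e_c$ from $L(c)$ to the fiber of $\widetilde Z$ over $X$, which varies continuously with $(X,c)$. If two transversals cross exactly once, then $e_c$ and $e_{c'}$ agree under the identification $L(c)\cong L(c')$.
\end{lemma}
\begin{proof}
Cut $X$ along $c$ and insert the annulus swept out by translating $c$ vertically through a distance $t$. This annulus contains a closed geodesic once $t$ exceeds the vertical oscillation of the developed image of $c$ about a straight line. We obtain a path from $X$ into $Z_c^\circ$, and $e_c$ is transport back along it. If $c$ is a closed geodesic, $e_c$ is evaluation at $X$.

By continuity, it suffices to deform $(X,c,c')$, keeping both curves transversal, until both are closed geodesics. First make $c$ geodesic as above, and straighten $c'$ where it crosses $c$. Lengthen the cylinder of $c$ in the direction of this straight segment. The oscillation of $c'$ stays bounded as the cylinder grows, so an insertion of bounded size makes $c'$ geodesic. If the cylinder was long enough, it still contains a closed geodesic after this insertion.
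\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The kernel of $\rho_*$ is the fundamental group of a component of $\P Z(S)$. A hyperelliptic component is the Teichm\"uller space of the pointed quotient sphere, so it is contractible. It remains to show that every covering $\widetilde Z\to Z^\circ$ has a section.

Blow up a regular point $o\in S$, with base points in the two directions tangent to $\phi$, and let $\cA$ be the resulting arc complex. Its vertices are admissible loops through $o$, and it is simply connected by Proposition \ref{pairs}. We first choose elements $s_\alpha\in L(\alpha)$ that correspond along all crossing edges of $\cA$.

Let $\sigma$ be a simplex with at most four vertices. By Proposition \ref{arcs}(1), there is a further loop $c$ from the top copy of $b_0$ to the bottom copy of $b_1$, which crosses all loops of $\sigma$. As shown in Proposition \ref{cylinder}, $Z_{c,\sigma}\cap Z^\circ$ is nonempty. Take a point of it with a long cylinder, and close up the strips by segments through one point of the core. Thus all loops of $\sigma$ are transversals on a single $X\in Z^\circ$. By Lemma \ref{transversal}, the identifications along crossing edges of $\sigma$ are all given by evaluation at $X$.

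For a non-crossing edge $\{\alpha,\beta\}$, identify $L(\alpha)$ with $L(\beta)$ through $L(u)$, where $u$ is a loop from the top copy of $b_0$ to the bottom copy of $b_1$. These loops $u$ form a connected complex by Proposition \ref{arcs}(2). By the previous paragraph, the identification does not depend on $u$. Adding such a $u$ to a triangle shows in the same way that the identifications around it compose to the identity. So the $s_\alpha$ exist, and any one of them determines the rest.

Push $o$ along a loop, keeping the base points tangent to $\phi$. This acts on $\cA$ and acts trivially on the sets $L(\alpha)$. The push along a vertex $\alpha$ fixes $\alpha$, so it preserves the whole family. The vertices of $\cA$ generate $\pi_1(S,o)$, since they include the first-return loops of a minimal horizontal flow to a short vertical segment. So all pushes preserve the family.

A transversal $c$ on $X\in Z^\circ$ now determines a point of $\widetilde Z$ over $X$. Indeed, moving $o$ onto $c$ and using the grading of $X$ makes $c$ a vertex of $\cA$, well defined up to pushes, and we take $e_c(s_c)$. Every $X$ has a transversal, and transversals persist nearby. It therefore suffices to show that this point does not depend on $c$ when the vertical flow of $X$ is minimal.

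Transversals that cross once give the same point by Lemma \ref{transversal}. If $c$ and $c'$ are disjoint, choose upward vertical segments from $c$ to $c'$ and from $c'$ to $c$, with interiors missing both curves. Joining them by forward arcs along $c'$ and $c$, and perturbing, gives a transversal that crosses each once. If $c$ and $c'$ meet at least twice, take an arc of $c'$ between consecutive intersections and close it up by a forward arc of $c$. After perturbation, this is a transversal that meets $c$ at most once and meets $c'$ fewer times than $c$ does. Induction on the number of intersections completes the proof.
\end{proof}

\section{Genus five}\label{S:five}

\begin{proposition}
For both non-hyperelliptic components $\P\cH$ of $\P\cH_8$, the map $\rho_*$ is not injective.
\end{proposition}
\begin{proof}
The cotangent class $\psi$ at the zero vanishes in $H^2(\P\cH;\Q)$. This is a case of \cite{C1}, and we recall the reason. The Weierstrass gaps at the zero are $\{1,2,3,4,9\}$ throughout the odd component and $\{1,2,3,5,9\}$ throughout the even one. Filtering the Hodge bundle by order of vanishing gives $\lambda=19\psi$ or $\lambda=20\psi$. On the other hand, squaring the relative canonical class gives $12\lambda=80\psi$.

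Suppose $\rho_*$ is injective. Then $\pi_1^{orb}(\P\cH)=\Mod_{5,1}[\phi]$, and the second rational cohomology of this group injects into that of $\P\cH$. The class $\psi$ is, up to sign, the Euler class of the central extension by the boundary twist. So the framed mapping class group of the genus five surface with one boundary circle has a nonzero homomorphism to $\Q$. This group is generated by twists about nonseparating admissible curves, and these are all conjugate, by Theorem B and the change-of-coordinates principle of \cite{CS}. The homomorphism therefore takes one value $t\ne0$ on all of them.

Admissible curves in the configurations $A_8$ and $E_8$ span framed surfaces of genus four with one boundary circle. Both have even Arf invariant. By the classification of framings \cite{RW}, they are isomorphic, and they embed in our surface. Their boundary twist equals both $(T_{a_1}\cdots T_{a_8})^{18}$ and $(T_{e_1}\cdots T_{e_8})^{15}$ \cite{Ma}. Hence $144t=120t$, a contradiction.
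\end{proof}

\end{document}
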